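\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\psd}{{\mathcal P}}\newcommand{\Oo}{{\mathcal O}}\newcommand{\Cc}{{\mathcal C}}
\newcommand{\gtm}{{\mathfrak m}}\newcommand{\gtn}{{\mathfrak n}}
\newcommand{\gtp}{{\mathfrak p}}\newcommand{\gtq}{{\mathfrak q}}
\newcommand{\x}{{\tt x}}\newcommand{\y}{{\tt y}}\newcommand{\z}{{\tt z}}
\renewcommand{\t}{{\tt t}}
\newcommand{\Sos}[1]{{\Sigma{#1}^2}}
\newcommand{\QM}{\operatorname{QM}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Sper}{\operatorname{Sper}}
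\newcommand{\ol}{\overline}

\begin{document}

\title[Approximation and determinacy for sums of squares]
{Artin approximation and finite determinacy for sums of squares
in local rings of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an element of an excellent henselian local ring containing $\Q$ is a sum of squares as soon as it is one modulo each power of the maximal ideal. No bound on the number of squares is assumed, and from real dimension $3$ on the Pythagoras number is infinite. More generally, strong Artin approximation holds for polynomial systems in which some unknowns are required to be sums of squares. For a polynomial, one jet decides whether it is a sum of squares of formal power series, and the order of this jet depends only on the degree and the number of variables. We give applications to saturated preorderings, semidefinite representations, and bad points of real analytic functions.
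\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s1}

An element of a commutative ring $A$ is \emph{positive semidefinite} if it is non-negative at every point of the real spectrum $\Sper(A)$. These elements form a set $\psd(A)$ that contains the set $\Sos{A}$ of finite sums of squares. For local rings with real residue field the two sets seldom agree, so the general problem is to recognize the elements of $\Sos{A}$. The usual way to show that a power series is not a sum of squares is to find an obstruction in finitely many of its terms. We prove that such an obstruction always exists, in any dimension.

All local rings below are noetherian and contain $\Q$. A local ring $(A,\gtm)$ and its finite modules carry the $\gtm$-adic topology, and $\widehat{A}$ is the completion. Given $h:=(h_1,\ldots,h_r)\in A^r$, we set $h_0:=1$ and write
$$
\QM_A(h):=\{\sigma_0h_0+\cdots+\sigma_rh_r:\ \sigma_i\in\Sos{A}\}
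$$
for the \emph{quadratic module} generated by $h$. The set $\Sos{A}$ (for $r=0$) and all finitely generated preorderings are of this form. The \emph{Pythagoras number} $p(A)\leq+\infty$ is the least $p$ such that each element of $\Sos{A}$ is a sum of $p$ squares.

\subsection*{Background}
Scheiderer \cite{sch1} proved that $\psd(A)=\Sos{A}$ for regular local rings of dimension $2$. Fernando \cite{f1} studied the excellent henselian local rings of dimension $2$ and embedding dimension $3$ with this property. He classified them when the residue field has a unique ordering and satisfies a finiteness condition. In higher dimension the following holds; see \cite{cdlr} for the Pythagoras numbers of power series rings.

\begin{thm}[Fernando--Ruiz--Scheiderer \cite{frs}]
If $A$ is an excellent ring of real dimension $\geq3$, then $\psd(A)\neq\Sos{A}$ and $p(A)=+\infty$.
\end{thm}

A main tool in low dimension is passage to the limit. If $A$ is excellent and henselian, strong Artin approximation for the equation $f=\y_1^2+\cdots+\y_p^2$ shows that the sums of $p$ squares form a closed set. Hence $\Sos{A}$ is closed if $p(A)<+\infty$. This is the reason for the finiteness condition in \cite{f1} (see \S4.2.1 there), and the same hypothesis appears in \cite[Cor.3.25]{sch2}. Closedness of $\Sos{A}$ is singled out in \cite{f2} as a necessary condition for $\psd(A)=\Sos{A}$.

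If $p(A)=+\infty$, the argument breaks down. The approximations of $f$ may use more and more squares, and then there is no equation to which Artin's theorem applies. The closest result we know in this situation is \cite[Thm.2.5, Cor.2.7]{sch1}: if $f\in\psd(A)$ and $\gtm$ is the only real prime ideal containing $f$, then a jet of $f$, of order depending on $f$, decides whether $f\in\Sos{A}$. For zero sets of positive dimension, \cite{bss} gives sufficient conditions for sums of squares representations. Benoist \cite{be} found obstructions in non-henselian local rings that no completion detects.

\subsection*{Main results}
Our first theorem needs no assumption on the dimension, the singularities, the zeros of $f$ or the Pythagoras number.

\begin{thm}[Closedness]\label{closed}
Let $(A,\gtm)$ be an excellent henselian local ring containing $\Q$. Then $\Sos{A}$ and all finitely generated quadratic modules of $A$ are closed:
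$$
\bigcap_{k\geq1}(\QM_A(h)+\gtm^k)=\QM_A(h).
$$
More generally, let $P:A^r\to A^s$ be given by homogeneous polynomials over $A$ of a common degree $e\geq1$. Then the finite sums of values of $P$ form a closed subset of $A^s$.
\end{thm}

Thus a formal, convergent or algebraic real power series is a sum of squares if and only if all its jets are. The last assertion covers sums of $e$th powers, and symmetric matrices of the form $GG^t$ with any number of columns in $G$.

The second theorem says that the condition `to be a sum of squares' can be added to the equations in strong Artin approximation.

\begin{thm}[Strong approximation]\label{strong}
Let $(A,\gtm)$ be an excellent henselian local ring containing $\Q$. Let $F$ be a finite system of polynomials in $A[\y_1,\ldots,\y_s]$ and $\Lambda\subset\{1,\ldots,s\}$. For each $c\geq1$ there exists $k\geq1$ with the following property. If $\ol{y}\in A^s$ satisfies
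$$
F(\ol{y})\equiv0\bmod\gtm^k\quad\text{and}\quad\ol{y}_i\in\Sos{A}+\gtm^k\ \text{ for }i\in\Lambda,
$$
then there exists $y\in A^s$ such that $y\equiv\ol{y}\bmod\gtm^c$, $F(y)=0$ and $y_i\in\Sos{A}$ for $i\in\Lambda$.
\end{thm}

For polynomial data the result is uniform. Write $\x:=(\x_1,\ldots,\x_n)$. For a field $\kappa$, let $\gtm$ be the maximal ideal of $\kappa[[\x]]$ and $\kappa\langle\x\rangle$ the subring of algebraic power series.

\begin{thm}[Finite determinacy]\label{det}
Given $n,r,d$, there exist integers $k=k(n,r,d)$ and $p=p(n,r,d)$ with the following property. For every field $\kappa$ of characteristic $0$ and all $f,h_1,\ldots,h_r\in\kappa[\x]$ of degree $\leq d$, the following are equivalent:
\begin{itemize}
\item[(i)] $f\in\QM_{\kappa[[\x]]}(h)+\gtm^k$.
\item[(ii)] $f\in\QM_{\kappa[[\x]]}(h)$.
\item[(iii)] $f=\sum_{i=0}^r\sum_{\ell=1}^p\theta_{i\ell}\,g_{i\ell}^2\,h_i$ for some $\theta_{i\ell}\in\Sos{\kappa}$ and $g_{i\ell}\in\kappa\langle\x\rangle$.
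\end{itemize}
\end{thm}

The proof gives no explicit values of $k$ and $p$. Example \ref{exp} shows that $k$ grows at least exponentially with $n$, even for non-negative $f$ and $r=0$.

\subsection*{Applications}
For a preordering $T$ of $A$, let $\Sat(T)$ be the set of elements that are non-negative at each point of $\Sper(A)$ where all of $T$ is. One calls $T$ \emph{saturated} if $T=\Sat(T)$. We remove the hypothesis $p(A)<+\infty$ from \cite[Cor.3.25]{sch2}.

\begin{cor}[Saturation]\label{sat}
Let $A$ be an excellent henselian local ring containing $\Q$. A finitely generated preordering $T$ of $A$ is saturated if and only if the preordering $\widehat{T}$ that it generates in $\widehat{A}$ is saturated. In particular, $\psd(A)=\Sos{A}$ if and only if $\psd(\widehat{A})=\Sos{\widehat{A}}$.
\end{cor}

A \emph{spectrahedral shadow} is a linear image of the solution set of a linear matrix inequality. Non-negative polynomials of bounded degree do not form one in general \cite{sch3}. Formal sums of squares do.

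\begin{cor}[Semidefinite representation]\label{shadow}
Let $R$ be a real closed field and $h\in R[\x]^r$. For each $d$, the polynomials of degree $\leq d$ that belong to $\QM_{R[[\x]]}(h)$ form a spectrahedral shadow.
\end{cor}

Finally, let $f,h_1,\ldots,h_r$ be analytic functions on a second countable real analytic manifold $X$ of dimension $n$. A \emph{representation of class $\Cc^k$} of $f$ on an open set is an identity $f=\sum_i\sigma_ih_i$ in which each $\sigma_i$ is a finite sum of squares of $\Cc^k$ functions. Analytic representations are defined in the same way. Call $a\in X$ a \emph{bad point} if $f$ has no analytic representation near $a$. Taylor expansions are known to obstruct differentiable representations \cite{bbcp}. For analytic data they are the only obstruction.

\begin{thm}[Bad points]\label{bad}
Let $Z\subset X$ be the set of bad points.
\begin{itemize}
\item[(i)] $Z$ is closed and semianalytic.
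\item[(ii)] $a\notin Z$ if and only if for each $k\geq1$ the function $f$ has a representation of class $\Cc^k$ on some neighborhood of $a$.
\item[(iii)] $Z=\varnothing$ if and only if $f=\sum_i\sigma_ih_i$ on $X$, where each $\sigma_i$ is a locally finite sum of squares of $\Cc^\infty$ functions.
\item[(iv)] Suppose $X=\R^n$ and $f,h_1,\ldots,h_r$ are polynomials of degree $\leq d$. Then $Z$ is semialgebraic, the single value $k=k(n,r,d)$ suffices in {\rm(ii)}, and $(n+1)p(n,r,d)$ squares suffice for each $\sigma_i$ in {\rm(iii)}.
\end{itemize}
\end{thm}

\subsection*{Structure of the article}
Section \ref{s2} collects the tools. In Section \ref{s3} we prove Theorem \ref{closed}. We do not try to bound the number of summands. We choose instead a minimal submodule inside which $f$ can still be approximated, and show that there a single approximation can be corrected to an identity. This is an adic counterpart of facial reduction in convex optimization \cite{bw}. The use of an ideal relative to which $f$ is an interior point goes back to \cite[\S3]{bss}, and absorbing a small error into the coefficients is a standard device, see \cite[\S2]{sch1}. In Section \ref{s4} we deduce Theorems \ref{strong} and \ref{det} by the ultraproduct method of \cite{bdld}. Section \ref{s5} contains the applications, and Appendix \ref{a} shows the limits of the results.

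\section{Basic tools}\label{s2}

\subsection{Approximation theorems}
The first statement combines the theorem of Pfister and Popescu \cite{pp} for complete local rings with the theorem of Rotthaus \cite{rt}.

\begin{thm}\label{sap}
Let $(A,\gtm)$ be an excellent henselian local ring containing $\Q$, for instance a complete one. Let $G$ be a finite system of polynomials over $A$ and $c\geq1$. There exists $k\geq c$ such that each solution of $G\equiv0\bmod\gtm^k$ in $A$ is congruent modulo $\gtm^c$ to a solution of $G=0$ in $A$. In particular, each solution in $\widehat{A}$ is a limit of solutions in $A$.
\end{thm}

\begin{thm}[{Artin \cite[Thm.6.1]{ar}}]\label{usap}
Given $n,s,d,c$, there exists $k$ with the following property. Let $\kappa$ be a field and $G$ a finite system of polynomials of degree $\leq d$ in $\kappa[\x,\y_1,\ldots,\y_s]$. Then each solution of $G\equiv0\bmod\gtm^k$ in $\kappa[[\x]]$ is congruent modulo $\gtm^c$ to a solution of $G=0$ in $\kappa\langle\x\rangle$.
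\end{thm}

The number of equations plays no role here, because $G$ can be replaced by a basis of its $\kappa$-linear span.

\subsection{Chains of submodules}
Submodules of a finite module over a local ring are closed, by Krull's intersection theorem. We need Chevalley's lemma \cite{ch} for chains that may be uncountable, so we recall its proof.

\begin{lem}\label{chev}
Let $(B,\gtn)$ be a complete local ring and $M$ a finite $B$-module. Let ${\mathcal N}$ be a non-empty chain of submodules of $M$, with intersection $N$. For each $k$ there exists $N'\in{\mathcal N}$ such that $N'\subset N+\gtn^kM$.
\end{lem}
\begin{proof}
As $M/\gtn^jM$ has finite length, there is a smallest module $L_j$ among the modules $N'+\gtn^jM$ with $N'\in{\mathcal N}$. A small enough $N'$ realizes both $L_j$ and $L_{j+1}$, so $L_j=L_{j+1}+\gtn^jM$. Given $u_k\in L_k$, choose successively $u_{j+1}\in L_{j+1}$ with $u_{j+1}\equiv u_j\bmod\gtn^jM$ for $j\geq k$. The limit $u$ of this sequence lies in every $L_j$. Hence it lies in $\bigcap_j(N'+\gtn^jM)=N'$ for every $N'\in{\mathcal N}$, that is, $u\in N$. As $u\equiv u_k\bmod\gtn^kM$, we get $L_k\subset N+\gtn^kM$.
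\end{proof}

\subsection{Weighted sums of squares}
Let $\kappa$ be a field of characteristic $0$. A \emph{weighted sum of $p$ squares} in a $\kappa$-algebra is an element $\sum_{\ell=1}^p\theta_\ell g_\ell^2$ with $\theta_\ell\in\Sos{\kappa}\setminus\{0\}$, where some $g_\ell$ may be zero. The weights allow us to treat fields of infinite Pythagoras number. They can be omitted if $\kappa$ is real closed.

\begin{lem}\label{gram}
Let $D$ be the number of monomials in $\x$ of degree $<k$. Each element of $\Sos{\kappa[[\x]]}$ is congruent modulo $\gtm^k$ to a weighted sum of $D$ squares.
\end{lem}
\begin{proof}
Let $v$ be the vector of these monomials. Modulo $\gtm^k$, a sum of squares equals $q(v)$, where $q$ is a quadratic form in $D$ variables that is a sum of squares of linear forms over $\kappa$. Diagonalize $q$. The diagonal coefficients are values of $q$, so they belong to $\Sos{\kappa}$.
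\end{proof}

\section{Proof of Theorem \ref{closed}}\label{s3}

We prove a statement with an arbitrary set of weights, because Section \ref{s4} requires it.

\begin{prop}[Closed cones]\label{cone}
Let $(B,\gtn)$ be a complete local ring containing $\Q$. Let $W$ be a multiplicatively closed set of units of $B$ that contains $1+\gtn$ and the positive rational numbers. Let $P:B^r\to M:=B^s$ be a polynomial map. Then
$$
C:=\Big\{\sum_{i=1}^qw_iP(a_i):\ q\geq0,\ w_i\in W,\ a_i\in B^r\Big\}
$$
is closed in $M$.
\end{prop}
\begin{proof}
Fix $f$ in the closure of $C$. Given a submodule $N\subset M$ and $k\geq1$, an \emph{$(N,k)$-expression} is a congruence
$$
f\equiv\sum_{i=1}^qw_iP(a_i)\bmod\gtn^kM,\quad\text{where }w_i\in W\text{ and }P(a_i)\in N.
$$
We call the $P(a_i)$ its \emph{terms}. We say that $N$ is \emph{admissible} if an $(N,k)$-expression exists for every $k$. By hypothesis $M$ is admissible.

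\smallskip
\noindent{\sc Step 1.} \emph{There exists a minimal admissible submodule.}

By Zorn's lemma it suffices to show that the intersection $N$ of a non-empty chain ${\mathcal N}$ of admissible submodules is admissible. Fix $c\geq1$ and generators $\nu_1,\ldots,\nu_t$ of $N$. Apply Theorem \ref{sap} to the system $P(\y)=\z_1\nu_1+\cdots+\z_t\nu_t$. We obtain $k$ such that, for each $a\in B^r$,
\begin{equation}\label{move}
P(a)\in N+\gtn^kM\ \Longrightarrow\ P(a')\in N\text{ for some }a'\equiv a\bmod\gtn^c.
\end{equation}
By Lemma \ref{chev} some $N'\in{\mathcal N}$ is contained in $N+\gtn^kM$. Take an $(N',c)$-expression and apply \eqref{move} to each of its terms separately. As $P(a')\equiv P(a)\bmod\gtn^cM$, the result is an $(N,c)$-expression. Thus $N$ is admissible.

\smallskip
From now on $N$ is a minimal admissible submodule.

\smallskip
\noindent{\sc Step 2.} \emph{For each $k$ there exists an $(N,k)$-expression whose terms generate $N$.}

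Let $N_k\subset N$ be the submodule generated by the terms of all $(N,k)$-expressions. For $j\geq k$, each $(N,j)$-expression is an $(N,k)$-expression, so its terms lie in $N_k$. Hence $N_k$ is admissible, and $N_k=N$ by minimality. As $N$ is finitely generated, there are $m\geq1$ such expressions whose terms together generate $N$. Add them and divide by $m$. Since $1/m\in W$, we obtain an $(N,k)$-expression with the desired property.

\smallskip
\noindent{\sc Step 3.} \emph{We have $f\in C$.}

As $N$ is closed and admissible, $f\in N$. By the Artin--Rees lemma there exists $k$ such that $N\cap\gtn^kM\subset\gtn N$. Take an $(N,k)$-expression as in Step 2. Then
$$
f-\sum_{i=1}^qw_iP(a_i)\in N\cap\gtn^kM\subset\gtn N.
$$
The $P(a_i)$ generate $N$, so this difference equals $\sum_i\mu_iP(a_i)$ for some $\mu_i\in\gtn$. Therefore
$$
f=\sum_{i=1}^qw_i(1+w_i^{-1}\mu_i)P(a_i)\in C.\qedhere
$$
\end{proof}

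\begin{proof}[Proof of Theorem \ref{closed}]
Let $f\in A^s$ be a limit of finite sums of values of $P$. Apply Proposition \ref{cone} with $B:=\widehat{A}$ and $W:=\Q_{>0}\cdot(1+\gtn)$. We obtain $f=\sum_iw_iP(a_i)$ with $w_i\in W$ and $a_i\in\widehat{A}^r$.

By Hensel's lemma each $w\in W$ has the form $(\alpha/\beta)u^e$, where $\alpha,\beta$ are positive integers and $u\in1+\gtn$. By homogeneity
$$
wP(a)=\alpha\beta^{e-1}P(ua/\beta),
$$
which is a finite sum of values of $P$. So for some $q$ the system $f=P(\y^{(1)})+\cdots+P(\y^{(q)})$ has a solution in $\widehat{A}$. By Theorem \ref{sap} it has one in $A$. This proves the last assertion. The first is the case $P(\y_0,\ldots,\y_r):=\sum_ih_i\y_i^2$.
\end{proof}

\section{Strong approximation and finite determinacy}\label{s4}

\subsection{Bounding the number of squares}\label{ultra}
Fix a non-principal ultrafilter on the positive integers. `Almost all $j$' means `all $j$ in some member of the ultrafilter'. Let $(\kappa_j)_j$ be fields of characteristic $0$ and $\kappa^*$ their ultraproduct. Taking the class of each coefficient defines a surjective ring homomorphism
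$$
\pi:\prod_j\kappa_j[[\x]]\to B:=\kappa^*[[\x]].
$$
Let $\gtn$ be the maximal ideal of $B$. There are only finitely many monomials of degree $<k$. Hence $\pi((g_j)_j)\in\gtn^k$ if and only if $g_j\in\gtm^k$ for almost all $j$.

\begin{lem}\label{bound}
Let $\sigma_j\in\Sos{\kappa_j[[\x]]}+\gtm^j$ for $j\geq1$. There exist an integer $p$ and weighted sums $\tau_j$ of $p$ squares in $\kappa_j[[\x]]$ such that $\pi((\sigma_j)_j)=\pi((\tau_j)_j)$. In particular, for each $k$ we have $\sigma_j\equiv\tau_j\bmod\gtm^k$ for almost all $j$.
\end{lem}
\begin{proof}
Let $\Theta\subset\kappa^*$ be the set of classes of sequences $(\theta_j)_j$ with $\theta_j\in\Sos{\kappa_j}\setminus\{0\}$. The set $W:=\{w\in B:\ w(0)\in\Theta\}$ satisfies the hypotheses of Proposition \ref{cone}. Put $\sigma:=\pi((\sigma_j)_j)$.

Fix $k$. For $j\geq k$, Lemma \ref{gram} shows that $\sigma_j$ is congruent modulo $\gtm^k$ to a weighted sum of $D$ squares, where $D$ does not depend on $j$. Applying $\pi$, we get $\sigma\equiv\sum_{\ell=1}^D\theta_\ell g_\ell^2\bmod\gtn^k$ with $\theta_\ell\in\Theta$ and $g_\ell\in B$.

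This holds for every $k$. By Proposition \ref{cone} for $P(\y):=\y^2$, there is an identity $\sigma=\sum_{\ell=1}^pw_\ell g_\ell^2$ with $w_\ell\in W$ and $g_\ell\in B$. Each $w_\ell/w_\ell(0)$ is a square in $B$, so we may assume $w_\ell\in\Theta$. Represent $w_\ell$ by a sequence of elements $\theta_{j\ell}\in\Sos{\kappa_j}\setminus\{0\}$ and write $g_\ell=\pi((g_{j\ell})_j)$. Then $\tau_j:=\sum_{\ell=1}^p\theta_{j\ell}g_{j\ell}^2$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{strong}}
Suppose the statement fails for some $c$. Then for each $j$ there is a counterexample $\ol{y}^{(j)}\in A^s$ with $k=j$. By Cohen's structure theorem $\widehat{A}$ is a quotient of $\kappa[[\x]]$, where $\kappa:=A/\gtm$. For $i\in\Lambda$, lift $\ol{y}^{(j)}_i$ to an element of $\Sos{\kappa[[\x]]}+(\x)^j$. Apply Lemma \ref{bound} to each of these sequences, and let $p$ be the largest of the integers obtained. Consider the following system over $A$, which does not depend on $j$:
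\begin{equation}\label{sys}
F(\y)=0,\qquad\y_i=\sum_{\ell=1}^p\t_{i\ell}\z_{i\ell}^2\quad(i\in\Lambda).
\end{equation}
Let $k\geq c$ be the integer given by Theorem \ref{sap} for \eqref{sys} and $c$.

For almost all $j$, the vector $\ol{y}^{(j)}$ extends to a solution of \eqref{sys} in $\widehat{A}/\gtm^k\widehat{A}=A/\gtm^k$ in which the residue of each $\t_{i\ell}$ lies in $\Sos{\kappa}\setminus\{0\}$. Fix such a $j$. We obtain an exact solution $(y,t,z)$ in $A$ with $y\equiv\ol{y}^{(j)}\bmod\gtm^c$, and the $t_{i\ell}$ have the same residues as before.

Choose a unit $\theta_{i\ell}\in\Sos{A}$ with the same residue as $t_{i\ell}$. Then $t_{i\ell}/\theta_{i\ell}\in1+\gtm$ is a square, so $t_{i\ell}\in\Sos{A}$. Hence $y_i\in\Sos{A}$ for $i\in\Lambda$. This contradicts the choice of $\ol{y}^{(j)}$.\qed

\subsection{The uniform version}
Theorem \ref{det} is a special case of the following result.

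\begin{thm}[Uniform strong approximation]\label{unif}
Given $n,s,d,c$ and $\Lambda\subset\{1,\ldots,s\}$, there exist $k,p$ with the following property. Let $\kappa$ be a field of characteristic $0$ and $F$ a finite system of polynomials of degree $\leq d$ in $\kappa[\x,\y_1,\ldots,\y_s]$. Suppose $\ol{y}\in\kappa[[\x]]^s$ satisfies
$$
F(\ol{y})\equiv0\bmod\gtm^k\quad\text{and}\quad\ol{y}_i\in\Sos{\kappa[[\x]]}+\gtm^k\ \text{ for }i\in\Lambda.
$$
Then there exists $y\in\kappa\langle\x\rangle^s$ such that $y\equiv\ol{y}\bmod\gtm^c$, $F(y)=0$, and $y_i$ is a weighted sum of $p$ squares in $\kappa\langle\x\rangle$ for each $i\in\Lambda$.
\end{thm}
\begin{proof}
Otherwise, for each $j$ there is a counterexample $(\kappa_j,F_j,\ol{y}^{(j)})$ with $k=p=j$. Apply Lemma \ref{bound} to $(\ol{y}^{(j)}_i)_j$ for each $i\in\Lambda$. We obtain an integer $p$, and weights $\theta^{(j)}_{i\ell}\in\Sos{\kappa_j}\setminus\{0\}$, with the following property. For each $k$ and almost all $j$, the vector $\ol{y}^{(j)}$ extends to a solution modulo $\gtm^k$ of the system
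$$
F_j(\y)=0,\qquad\y_i=\sum_{\ell=1}^p\theta^{(j)}_{i\ell}\z_{i\ell}^2\quad(i\in\Lambda).
$$
These systems have $s+p\cdot\#\Lambda$ unknowns and degree $\leq\max\{d,2\}$. So Theorem \ref{usap} provides one $k$ that works for all of them and for the given $c$. Choose $j\geq p$ for which the approximate solution modulo $\gtm^k$ exists. We get an exact solution in $\kappa_j\langle\x\rangle$ with $y\equiv\ol{y}^{(j)}\bmod\gtm^c$. As $p\leq j$, this contradicts the choice of the $j$th counterexample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are clear. For (i)$\Rightarrow$(iii), apply Theorem \ref{unif} with $c=1$ to the equation $f-\sum_{i=0}^rh_i\y_i=0$. It has degree $\leq d+1$, and we require all $r+1$ unknowns to be sums of squares.
\end{proof}

\section{Applications}\label{s5}

\subsection{Saturated preorderings}
We use the abstract Positivstellensatz \cite[\S4.4]{bcr}: an element $f$ belongs to $\Sat(T)$ if and only if
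\begin{equation}\label{pos}
sf=f^{2m}+t\quad\text{for some }s,t\in T\text{ and }m\geq0.
\end{equation}

\begin{proof}[Proof of Corollary \ref{sat}]
Write $T=\QM_A(h)$, so that $\widehat{T}=\QM_{\widehat{A}}(h)$. Suppose $T$ is saturated and let $f\in\Sat(\widehat{T})$. Take an identity \eqref{pos} with $s,t\in\widehat{T}$, and expand $s,t$ in terms of the $h_i$ and finitely many squares. Regard $f$ and the elements being squared as unknowns. This gives one polynomial equation over $A$ with a solution in $\widehat{A}$. By Theorem \ref{sap}, $f$ is a limit of elements of $A$ that satisfy an identity \eqref{pos} with $s,t\in T$. These elements lie in $\Sat(T)=T\subset\widehat{T}$. By Theorem \ref{closed} $\widehat{T}$ is closed, so $f\in\widehat{T}$.

Conversely, suppose $\widehat{T}$ is saturated and let $f\in\Sat(T)$. By \eqref{pos} we have $f\in\Sat(\widehat{T})=\widehat{T}$. Theorem \ref{sap}, applied to a representation of $f$ in $\widehat{T}$, gives $f\in T$.
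\end{proof}

\subsection{Semidefinite representations}
Let $R$ be a real closed field and $v$ the vector of monomials of degree $<k$. For $f,h_i\in R[[\x]]$, the condition $f\in\QM_{R[[\x]]}(h)+\gtm^k$ means that there are positive semidefinite matrices $G_0,\ldots,G_r$ over $R$ with
\begin{equation}\label{sdp}
f\equiv\sum_{i=0}^rh_i\,v^tG_iv\bmod\gtm^k.
\end{equation}
By the Tarski--Seidenberg theorem, this is a semialgebraic condition on the coefficients of degree $<k$ of $f,h_1,\ldots,h_r$.

\begin{proof}[Proof of Corollary \ref{shadow}]
Let $d'\geq d$ bound the degrees of the $h_i$, and put $k:=k(n,r,d')$. For fixed $h$, the congruence \eqref{sdp} is a finite system of linear equations in $(f,G_0,\ldots,G_r)$. By Theorem \ref{det}, the set in the statement is the projection of its solutions with all $G_i$ positive semidefinite.
\end{proof}

\subsection{Bad points of analytic functions}
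We first show that the order of determinacy is locally bounded in an analytic family. Write $T_ag\in\R[[\x]]$ for the Taylor series of $g(a+\x)$.

Let $K\subset\R^n$ be a closed cube and $\Oo$ the ring of germs along $K$ of real analytic functions. This ring is noetherian \cite{fr}. Its maximal ideals correspond to the points of $K$, and the completions at them are isomorphic to $\R[[\x]]$. Thus $\Oo$ is regular, and it satisfies the Jacobian criterion \cite[\S40, Thms.100--102]{m}:
\begin{itemize}
\item[(J)] Each prime ideal $\gtp\subset\Oo$ of height $e$ contains elements $g_1,\ldots,g_e$ such that some $e\times e$ minor of $(\partial g_i/\partial\x_\ell)$ is not in $\gtp$.
\end{itemize}
We also use Popescu's theorem \cite{po}: if a homomorphism $\Oo\to B$ of noetherian rings is regular, then $B$ is a filtered colimit of smooth $\Oo$-algebras.

\begin{lem}\label{family}
Let $f,h_1,\ldots,h_r\in\Oo$. There exists $k$ such that $a\in K$ is not a bad point whenever $T_af\in\QM_{\R[[\x]]}(T_ah)+\gtm^k$.
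\end{lem}
\begin{proof}
Otherwise there are bad points $a_j\in K$ and $\sigma_{ij}\in\Sos{\R[[\x]]}$ such that
$$
T_{a_j}f\equiv\sum_{i=0}^r\sigma_{ij}T_{a_j}h_i\bmod\gtm^j.
$$
Use the notation of \S\ref{ultra} with $\kappa_j:=\R$, and define
$$
\varphi:\Oo\to B=\R^*[[\x]],\quad g\mapsto\pi((T_{a_j}g)_j).
$$
By Lemma \ref{bound}, each $\pi((\sigma_{ij})_j)$ is a finite sum of squares in $B$. So for some $p$ the equation
\begin{equation}\label{rep}
f=\sum_{i=0}^r\sum_{\ell=1}^ph_i\z_{i\ell}^2
\end{equation}
has a solution in the $\Oo$-algebra $B$.

We claim that $\varphi$ is regular. Let $\gtq\subset B$ be a prime ideal, $\gtp:=\varphi^{-1}(\gtq)$, and $g_1,\ldots,g_e$ as in (J). The Jacobian condition makes the $g_i$ linearly independent modulo $\gtp^2\Oo_\gtp$, so they form a regular system of parameters of $\Oo_\gtp$. As $\varphi$ commutes with partial derivatives, the $\varphi(g_i)$ have a Jacobian minor outside $\gtq$. So they are part of a regular system of parameters of $B_\gtq$. By the local flatness criterion $\Oo_\gtp\to B_\gtq$ is flat, and its closed fiber is regular. This holds for all $\gtq$ and the characteristic is $0$, so the claim follows.

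By Popescu's theorem, \eqref{rep} has a solution in a smooth $\Oo$-algebra $S$ that admits an $\Oo$-algebra homomorphism to $B$. Taking constant terms gives a homomorphism $S\to\R^*$, which sends $g\in\Oo$ to the class of $(g(a_j))_j$. Choose a finite presentation of $S$ over $\Oo$, and represent the images of the generators by sequences of real numbers. The finitely many relations then hold for almost all $j$.

For such a $j$ we have a homomorphism $S\to\R$ that extends evaluation at $a_j$. By smoothness it lifts to a homomorphism $S\to\R[[\x]]$ that extends $T_{a_j}$. Thus \eqref{rep} has a formal solution at $a_j$. The ring of analytic germs at $a_j$ is excellent and henselian, so by Theorem \ref{sap} there is an analytic solution. This is a contradiction, because $a_j$ is a bad point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bad}]
(i) The complement of $Z$ is open by definition. Work on a closed cube $K$ in a chart, and take $k$ as in Lemma \ref{family}. A point $a\in K$ lies outside $Z$ if and only if \eqref{sdp} can be solved for $T_af$ and $T_ah$. This is a semialgebraic condition on finitely many derivatives of $f,h_i$ at $a$, and these are analytic functions of $a$. Hence $Z$ is semianalytic.

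(ii) The Taylor expansion of order $k$ of a representation of class $\Cc^k$ shows that $T_af\in\QM_{\R[[\x]]}(T_ah)+\gtm^k$. If this holds for all $k$, then $a\notin Z$ by Theorem \ref{closed} for the ring of analytic germs. The converse is clear.

(iii) If such $\sigma_i$ exist, then $Z=\varnothing$ by (ii). Conversely, suppose $Z=\varnothing$. Choose a locally finite open cover $(U_\alpha)_\alpha$ of $X$ with analytic representations $f=\sum_{i,\ell}g_{\alpha i\ell}^2h_i$ on $U_\alpha$. Choose $\Cc^\infty$ functions $\phi_\alpha$ supported in $U_\alpha$ with $\sum_\alpha\phi_\alpha^2=1$. Then take $\sigma_i:=\sum_{\alpha,\ell}(\phi_\alpha g_{\alpha i\ell})^2$.

(iv) Translations preserve degrees, and algebraic power series over $\R$ converge. So by Theorem \ref{det}, $a\notin Z$ if and only if \eqref{sdp} can be solved for $T_af$ and $T_ah$ with $k=k(n,r,d)$. In that case $p=p(n,r,d)$ squares suffice for each $i$ near $a$. This gives the first two assertions.

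For the last one, recall that each open cover of $\R^n$ has a locally finite open refinement that is a union of $n+1$ families of pairwise disjoint sets \cite{o}. Use such a cover in (iii). When $\alpha$ runs through one family, $\sum_\alpha(\phi_\alpha g_{\alpha i\ell})^2=(\sum_\alpha\phi_\alpha g_{\alpha i\ell})^2$. So each $\sigma_i$ is a sum of $(n+1)p$ squares.
\end{proof}

\appendix
\section{Examples}\label{a}

\begin{example}[Growth of the order of determinacy]\label{exp}
For $n\geq2$ and $d\geq4$ we show that
$$
k(n+2,0,2d)>2d^{n-1}+6.
$$
Let $M:=\x_n^4\y^2+\x_n^2\y^4+\z^6-3\x_n^2\y^2\z^2$ be Motzkin's form, which is non-negative but not a sum of squares of forms. Put $e:=d^{n-1}$ and $u_i:=\x_i-\x_{i+1}^d$ for $1\leq i<n$. Consider the non-negative polynomial of degree $2d$
$$
f:=u_1^2+\cdots+u_{n-1}^2+\x_1^2M.
$$

The substitution $\x_i\mapsto\x_n^{d^{n-i}}$ takes $f$ to $\x_n^{2e}M$. If $f$ were a sum of squares in $\R[[\x,\y,\z]]$, comparing initial forms would make $\x_n^{2e}M$ a sum of squares of forms. Each of these forms would be divisible by $\x_n^e$, so $M$ would be a sum of squares. Hence $f\notin\Sos{\R[[\x,\y,\z]]}$.

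On the other hand, put $\xi:=\x_n^e$. Summing the differences $\x_i^{d^{i-1}}-\x_{i+1}^{d^i}$ gives $\x_1=\xi+\lambda$, where $\lambda=\sum_ia_iu_i$, $a_1=1$ and $a_i\in\gtm$ for $i\geq2$. With $\gamma:=\frac14-M$, Lagrange's identity gives
\begin{multline*}
f-\xi^2M+4\xi^2M^2=\Big(1-\gamma\sum_ia_i^2\Big)\sum_iu_i^2\\
+\gamma\sum_{i<j}(a_iu_j-a_ju_i)^2+\Big(\frac{\lambda}{2}+2\xi M\Big)^2.
\end{multline*}
The series $1-\gamma\sum_ia_i^2$ and $\gamma$ have constant terms $\frac34$ and $\frac14$, so they are squares. As $\xi^2M\in\gtm^{2e+6}$, the polynomial $f$ is a sum of squares modulo $\gtm^{2e+6}$.
\end{example}

\begin{example}[Finite generation is needed]
Let $Q$ be the quadratic module of $\R[[\t,\y]]$ generated by all $\t^j-\y$ with $j\geq1$. Then $-\y$ lies in the closure of $Q$. Order the field $\R((\t))((\y))$ so that $\t>0$ and $\y>0$. All generators of $Q$ are positive for this ordering, whereas $-\y$ is negative. So $-\y\notin Q$.
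\end{example}

\begin{example}[The henselian hypothesis is needed]
Benoist \cite[Thm.0.3]{be} constructs a non-negative polynomial in three variables that is a sum of squares in $\R[[\x_1,\x_2,\x_3]]$ but not in $A:=\R[\x_1,\x_2,\x_3]_{(\x_1,\x_2,\x_3)}$. So for this excellent regular local ring, $\Sos{A}$ is not even closed in $\psd(A)$.
\end{example}

\end{document}
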